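\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\calH}{\mathcal H}
\newcommand{\Hint}{\mathcal H_{\mathrm{int}}}
\newcommand{\calN}{\mathcal N}
\newcommand{\calT}{\mathcal T}
\newcommand{\calO}{\mathcal O}
\newcommand{\calW}{\mathcal W}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\DD}{\mathsf D}
\newcommand{\la}{\lessapprox}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}
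\DeclareMathOperator*{\slim}{s-lim}

\begin{document}
\title[Scattering for time-dependent $N$-body operators]{Scattering for time-dependent $N$-body Schr\"odinger operators in dimensions two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove asymptotic completeness for any number of quantum particles in $\R^d$, $d\geq2$, with smooth pair potentials that decay like $|x|^{-\mu}$ for some $\mu>1$ and depend on time in an arbitrary way. There is no smallness condition and no spectral assumption. Every state separates into freely moving clusters of diameter $o(t)$, and the free channel has a purely spatial description. For time-periodic potentials the clusters are Floquet bound states. This proves the completeness conjecture for time-periodic short-range $N$-body systems, for smooth potentials in all dimensions $d\geq 2$.
\end{abstract}
\maketitle
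\tableofcontents

\section{Introduction}
This paper concerns the long-time behavior of $N$ quantum particles whose short-range interactions vary in time. In every dimension $d\geq2$, we show that each state breaks up into clusters which move freely and have diameter $o(t)$. The interactions may be large, they may decay at any rate $|x|^{-\mu}$ with $\mu>1$, and their time dependence is unrestricted. When it is periodic, we obtain asymptotic completeness in the usual sense.

We begin with the geometric background. For a static short-range potential, Enss \cite{En} used phase space localization to prove that the wave operator $\Omega$ is complete:
\[
\calH=\Ran(\Omega)\oplus\calH_{\mathrm{pp}}(H).
\]
Black and Malinovitch \cite{BM1,BM2} asked what remains of this picture when the potential decays only along some rays. For potentials that decay in a collection of cones, they described $\Ran(\Omega)$ and its complement microlocally. They obtained a description by position alone when the cones have aperture at least $\pi$. In narrower cones the obstacle is that a state might bounce between the walls forever.

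The basic example of decay in narrow cones is an $N$-body potential, which decays along every ray that avoids the collision planes. For static short-range interactions, completeness is due to Sigal and Soffer \cite{SS}, with later proofs by Graf \cite{Gr} and Yafaev \cite{Yf} and a long-range extension by Derezi\'nski \cite{De}. These proofs control the bouncing through conservation of energy. When the interactions depend on time, each collision can supply the energy for the next one, and the particles might accelerate without bound.

For $N=2$, completeness in the periodic case goes back to Yajima \cite{Y1} and Howland \cite{Ho}; for general time dependence see Kitada and Yajima \cite{KY} and Soffer and Wu \cite{SW}. For $N\geq3$ there are results under strong additional hypotheses \cite{Na}, energy bounds for small potentials in $d\geq3$ \cite{Y2}, and completeness in an electric field of nonzero mean \cite{Ad}. M\o ller and Skibsted \cite{MS} developed the spectral theory of periodic $N$-body systems. The closest work to ours is that of Skibsted \cite{Sk}, who proved that the periodic channels span exactly the continuous states of finite asymptotic energy. He states completeness as a conjecture, open for $N\geq3$, the missing point being an upper bound on velocities.

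Our proof rests on showing that \emph{a breakup is final}. When a small cluster splits, the uncertainty principle spreads its fragments over many directions. The other particles move along nearly polygonal paths with few corners, so for $d\geq2$ they miss the fragments with high probability. A state orthogonal to all channels can therefore have almost no breakups, and we deduce that it does not spread. The main difficulty is that a cluster may decay coherently over a very long time, so that all errors must be measured against the outgoing flux instead of the norm of the state.

Several ingredients come from earlier work. The convex functions are those of Graf and Yafaev; see also \cite{DG}. Phase space observables enter as in Davies \cite{Da} and \cite{BM2}. Dispersion in a relative coordinate was used by Iorio and O'Carroll \cite{IO} for weak coupling in $d\geq3$, and cutoffs in $x-tp$ are central in \cite{SW}. The smoothness of non-scattering states has a nonlinear precedent in \cite{Ta}. Our count of corners resembles the finiteness of broken bicharacteristics in \cite{Va}.

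Finally, we do not treat $d=1$, long-range tails, or potentials of limited smoothness, so the conjecture in the full generality of \cite{Sk} is not decided here.

\section{Model}
Fix $N\geq2$, $d\geq2$ and masses $m_i>0$. Let $\calH=L^2(X)$, where
\[
X=\Big\{x\in(\R^d)^N\ \Big|\ \sum m_ix_i=0\Big\},\qquad x\cdot x'=\sum m_i\,x_i\cdot x_i'.
\]
For a set $B$ of particles, let $X^B=\{x\in X\mid x_i=0\text{ for }i\notin B\}$ and let $x^B$ be the orthogonal projection of $x$ onto $X^B$. For a partition $a$ of some or all of the particles, let $X^a=\bigoplus_{B\in a}X^B$ and $X_a=(X^a)^\perp$, and write $x=x^a+x_a$. We write $a'\leq a$ if $a'$ refines $a$. The letter $b$ always denotes a pair, and $b\leq a$ means that $b$ lies in a block of $a$.

With $p=-i\nabla$, we consider
\[
H(t)=\tfrac12p^2+\sum_bV_b(t,x^b),\qquad t\in\R.
\]
The $V_b$ are real, they and their spatial derivatives are continuous, and for some $\mu>1$ and all $\alpha$
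\begin{equation}\label{decay}
|\partial_y^\alpha V_b(t,y)|\leq C_\alpha\langle y\rangle^{-\mu-|\alpha|}.
\end{equation}
We may assume $\mu\leq2$. Let $I_a=\sum_{b\not\leq a}V_b$ and $H_a=H-I_a$, and let $U(t,s)$ and $U_a(t,s)$ be the propagators of $H$ and $H_a$. Here are two examples, to which we return in Section \ref{Examples}.

\begin{example}[Conical decay]\label{ex1}
Let $A_r$ be the set of points at distance more than $r$ from all collision planes $X_b$. The potential is $O(r^{-\mu})$ on $A_r$, so it decays in cones as in \cite{BM2}. For $N\geq3$ every half-space through the origin meets a collision plane, so these cones are narrow.
\end{example}

\begin{example}[Oscillating field]\label{ex2}
Consider charged particles with static pair potentials $W_{ij}$ satisfying \eqref{decay}, in a uniform electric field which is periodic with mean zero. Passing to a moving frame gives the potentials $W_{ij}(x_i-x_j+e_i(t)-e_j(t))$ with periodic $e_i$; see \cite{MS,Sk}. These satisfy \eqref{decay}.
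\end{example}

\section{Definitions and Results}
\subsection{Notation and Conventions}
\begin{itemize}
\item $\psi_t=U(t,0)\psi$, and $\chi_E$ is the indicator function of $E$.
\item $\theta$ is smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
\item $\bar x_B$ is the center of mass of $B$. The projections of $p$ onto $X^B\cap X_{a'}$ and $X^a\cap X_{a'}$ are $p^B_{a'}$ and $p^a_{a'}$.
\item $A_r(a)=\{x\mid |x^b|\geq r\text{ for all }b\not\leq a\}$.
\item For a function of $(t,x,p)$ we put $\dot\sigma=\partial_t\sigma+p\cdot\nabla_x\sigma$.
\item All objects, including the origin of time, may depend on a parameter $T\to\infty$. We write $F\la F'$ if $F\leq T^{o(1)}F'$, and call $v>0$ \emph{moderate} if $v+v^{-1}\la1$. Time intervals have length at most a fixed power of $T$. Errors of size $O(T^{-\infty})$ are usually omitted.
\end{itemize}
An estimate valid for all $T$-dependent choices of its data is uniform in them. We also use the following \emph{diagonal principle}. If an inequality holds for large $T$ whenever certain parameters are moderate, then for some $\beta>0$ it holds for large $T$ whenever they lie in $[T^{-\beta},T^\beta]$. Otherwise, counterexamples with $T_j\to\infty$ and $\beta_j\to0$ would form a moderate family.

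By projecting on a suitable axis and cutting at the largest gap, one finds for each $x\in X$ a partition $a$ into two blocks with
\begin{equation}\label{cut}
|x_a|\geq c_0|x|,\qquad |x^b|\geq c_0|x|\quad\text{for all }b\not\leq a,
\end{equation}
where $c_0>0$ depends only on $d$ and the masses.

\subsection{The scattering and interacting subspaces}
For a partition $a$ of all the particles, let
\[
\Omega_a=\slim_{t\to\infty}U(0,t)U_a(t,0).
\]
We write $\Omega$ when $a$ consists of singletons. The interacting subspace is
\[
\Hint=\{\psi\in\calH\mid \forall v>0,\ \lim_{t\to\infty}\|\chi_{|x|>vt}\psi_t\|=0\}.
\]
Let $\Hint^a\subset L^2(X^a)$ be the tensor product of the interacting subspaces of the blocks of $a$. Our main theorem is the following.

\begin{theorem}\label{main}
Let $N\geq2$ and $d\geq2$, and assume \eqref{decay} with $\mu>1$.
\begin{enumerate}
\item[(i)] (Existence) Every $\Omega_a$ exists on all of $\calH$.
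\item[(ii)] (Completeness) With the sum running over all partitions,
\[
\calH=\bigoplus_a\Omega_a\big(\Hint^a\otimes L^2(X_a)\big).
\]
\end{enumerate}
\end{theorem}

The partition with one block contributes $\Hint$. In particular, every state has a finite asymptotic velocity, and the free channel can be recognized from position alone.

\begin{theorem}\label{spatial}
Under the same assumptions,
\begin{align*}
\Ran(\Omega)&=\overline{\{\psi\mid\exists v>0,\ \lim_{t\to\infty}\|\chi_{A_{vt}^c}\psi_t\|=0\}},\\
\Ran(\Omega)^\perp&=\{\psi\mid\forall v>0,\ \lim_{t\to\infty}\|\chi_{A_{vt}}\psi_t\|=0\}.
\end{align*}
\end{theorem}

\begin{theorem}\label{periodic}
Assume in addition that each $V_b$ is $C^2$ and $1$-periodic in $t$, with $\partial_tV_b$ and $|y|\nabla_y\partial_tV_b$ bounded. Then $\Hint=\calH_{\mathrm{pp}}(U(1,0))$, and likewise for every subsystem. Hence the channels built from Floquet bound states of the clusters span $\calH_{\mathrm{pp}}(U(1,0))^\perp$.
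\end{theorem}

\subsection{Phase space estimates}\label{tools}
We collect here the tools for the proofs. They hold for every $d\geq1$ and are proved in the appendices. They also apply to $H_a$, in which case only the pairs $b\leq a$ are taken into account.

\begin{lemma}\label{momentum}
Let $\pi_q=\chi_{|p-q|\leq1}$.
\begin{enumerate}
\item[(i)] For every $m$, $\|\pi_{q'}U(t,s)\pi_q\|\leq C_m\langle t-s\rangle\langle q-q'\rangle^{-m}$.
\item[(ii)] Let $\lambda\to\infty$, and let $\varphi(t)$ be a solution of norm $O(1)$ on an interval of length $\lambda^{O(1)}$. Suppose that $\varphi(s)$ has momenta within $C\lambda^{1/2}$ of $q$ and is located in $\{l\cdot x\geq r\}$, where $|l|=1$. Then $\varphi(t)$ is located in $\{l\cdot x\geq r-1+(t-s)\,l\cdot q-|t-s|\lambda^{2/3}\}$.
\end{enumerate}
Here localization is meant up to $O(\lambda^{-\infty})$; for momenta, this is in every norm $\|\langle p-q\rangle^k\cdot\|$.
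\end{lemma}

Call $\varphi$ \emph{tame} if $\|\langle p\rangle^k\varphi\|\la1$ for every $k$. By (i), Schur's test and interpolation, $\|\langle p\rangle^kU(t,s)\langle p\rangle^{-k}\|\leq C_{k,\kappa}\langle t-s\rangle^\kappa$ for every $\kappa>0$. Thus the dynamics preserves tameness. A \emph{tame solution} is a uniformly tame family $\Psi(t)$ with $(i\partial_t-H)\Psi=O(T^{-\infty})$. We fix a moderate $K$ so large that the tame vectors under discussion have momenta at most $K/2$, up to $O(T^{-\infty})$. Phase space is tacitly restricted to $|p|\leq2K$.

\begin{lemma}\label{convex}
There is a constant $C_0$ and, for each $\rho>0$, there are smooth convex functions $f_{\rho,l}$ ($l\in X$, $|l|\leq1$) and $\langle\cdot\rangle_\rho$ on $X$ with the following properties.
\begin{enumerate}
\item[(i)] Their gradients are orthogonal to $X^b$ wherever $|x^b|\leq\rho$.
\item[(ii)] $|x|+\rho\leq f_{\rho,l}\leq C(|x|+\rho)$, $|f_{\rho,l}-f_{\rho',l}|\leq C(\rho+\rho')$, and $|\partial^\alpha f_{\rho,l}|\leq C_\alpha\rho^{1-|\alpha|}$ for $\alpha\neq0$.
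\item[(iii)] $\xi_{\rho,l}:=f_{\rho,l}-f_{\rho,0}=l\cdot x+O(\rho)$, and $\xi_{\rho,l}=l\cdot x$ if $l\in X_a$ and $x\in A_{C_0\rho}(a)$.
\item[(iv)] $r=\langle x\rangle_\rho$ satisfies $|x|\leq r\leq|x|+C_0\rho$, $r\geq\rho$, $|\partial^\alpha(r^2-|x|^2)|\leq C_\alpha\rho^{2-|\alpha|}$, and
\begin{equation}\label{radial}
|p_a-\dot r\,x_a/r|^2\leq r\ddot r\qquad\text{for }x\in A_{C_0\rho}(a).
\end{equation}
\end{enumerate}
\end{lemma}
We put $\xi_\rho=\sum_l\xi_{\rho,l}\,l$, where $l$ runs over an orthonormal basis. Thus $\xi_\rho=x+O(\rho)$.

Let $h$ be a negative power of $T$ and let $r_0=h^{-3}$. Let $\calW:\calH\to L^2(X\times X)$ be the isometric wave packet transform with Gaussians of width $h^{-2}$ in position. It defines the positive operator-valued measure $P(E)=\calW^*\chi_E\calW$ and the measures $\mm_\varphi(E)=\langle\varphi,P(E)\varphi\rangle$. For a tame solution we put
\[
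\mm_t=\mm_{\Psi(t)},\qquad \calT(E)=\int\mm_t(E)\,dt,
\]
so that $\calT(E)$ is the time spent in $E$.

Let $S$ be the class of symbols with $|\partial_x^\alpha\partial_p^{\alpha'}\sigma|\la h^{3|\alpha|-|\alpha'|}$, and let $\Op(\sigma)$ be the Weyl quantization of $\sigma\,\theta(|p|/K)$. Call $\sigma\in S$ \emph{admissible} if $\nabla_{p^b}\sigma=0$ wherever $|x^b|\leq r_0$, for every $b$.

\begin{lemma}\label{calculus}
Between tame vectors, the following hold up to an arbitrary negative power of $T$.
\begin{enumerate}
\item[(i)] For $\sigma\in S$, $\Op(\sigma)=\calW^*(\sigma+h\sigma')\calW$ with $\sigma'\in S$ and $\supp\sigma'\subset\supp\sigma$.
\item[(ii)] For admissible $\sigma$, $\partial_t\Op(\sigma)+i[H,\Op(\sigma)]=\Op(\dot\sigma+h\sum_be_b)$. If $|x^b|^{-1}\nabla_{p^b}\sigma=\sum c_j\sigma_j$ with $c_j>0$ and $\sigma_j\in S$, then $e_b=\sum c_j\sigma_j'$ with $\sigma_j'\in S$ and $\supp\sigma'_j\subset\supp\sigma_j$.
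\end{enumerate}
\end{lemma}

Let $\DD\sigma=\big(\dot\sigma,(|x^b|^{-1}\nabla_{p^b}\sigma)_b\big)$, and note that $\DD$ obeys the product and chain rules. We write $\var\sigma\la M$ if $\DD\sigma$ is a sum of $O(\log T)$ terms $c_j\sigma_j$, with $c_j>0$ and $\sigma_j$ bounded in $S$, such that $1+\sum c_j\calT(\supp\sigma_j)\la M$. For admissible $\sigma$, Lemma \ref{calculus} gives the \emph{transport inequality}
\begin{equation}\label{transport}
\Big|\int\sigma\,d\mm_{t_1}-\int\sigma\,d\mm_{t_0}-\int_{t_0}^{t_1}\!\!\int\dot\sigma\,d\mm_t\,dt\Big|\la h\var\sigma.
\end{equation}

A \emph{passage of size $L$} is a subset of a union of boundedly many sets of the form
\[
\{x\in A_{C_0r_0}(a),\ |x_Y|\leq L,\ |p_Y|\geq v\},
\]
where $v$ is moderate, $Y$ is a subspace of $X_a$, and $x_Y,p_Y$ are the projections onto $Y$. The next estimate does not depend on the length of the time interval, up to factors $T^{o(1)}$.

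\begin{proposition}\label{passage}
Let $Z$ be a passage of size $L\geq r_0$. Then $\calT(Z)\la L$ for every tame solution. Moreover, for each $\kappa>0$ there is an admissible $\gamma\geq\chi_Z$ with $\var\gamma+L^{-1}\calT(\supp\gamma)\la T^\kappa$.
\end{proposition}

An \emph{$r$-path} is a continuous, piecewise affine curve in $X$ of speed less than $3K$, whose velocity jumps at each corner by a vector in the span of those $X^b$ with $|x^b|<r$. These are classical trajectories for arbitrary pair forces of range $r$.

\begin{lemma}\label{polygon}
The time interval of an $r$-path of duration $L$ can be cut into at most $C\log^{2N}(2+KL/r)$ pieces, on each of which the path is within $Cr$ of an affine function.
\end{lemma}

\begin{proposition}\label{transfer}
Let $h=\ep^{20}$ and $L\geq\ep^{-100}$. Let $w(x,p)\geq0$ be bounded, with $L|\nabla_xw|+|\nabla_pw|\la\ep^{-5}L^{-1}$. Suppose that $\int w(x,\dot x)\,dt\leq M$ along every $\ep^4L$-path of duration $L$. Then for every tame solution and every admissible $\gamma\geq0$,
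\[
\iint\gamma w\,d\mm_t\,dt\la(M+\ep)\big(\var\gamma+L^{-1}\calT(\supp\gamma)\big).
\]
\end{proposition}

\section{Existence of the Wave Operators}
A \emph{splitting} is a set $G$ of particles together with a partition $c$ of $G$ into at least two blocks. Let $a$ be the partition obtained by adding the complement of $G$ as one more block, if it is nonempty. Let $Y=X^G\cap X_c$, and write $x=y+z$ with $y\in Y$ and $z\in Y^\perp$. Then
\[
H_a(t)=\tfrac12p_Y^2+H'(t),
\]
where $H'$ acts on $L^2(Y^\perp)$; we call its propagator $U'$. In particular, the group $SO(Y)$ commutes with $U_a$. For each $b\not\leq a$, the projection $Y\to X^b$ is onto.

Given $\ell\geq1$, $u>0$ and $q\in Y$ with $|q|\geq4u$, let
\[
\Pi(\tau)=\chi_{|y|\leq\ell}\,e^{i\tau p_Y^2/2}\,\theta(|p_Y-q|/u).
\]
Unless stated otherwise, $u$ and $|q|$ are moderate. One-dimensional local smoothing in the direction of $q$ gives
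\begin{equation}\label{smoothing}
\int_\R\|\Pi(\tau)\varphi\|^2\,d\tau\la\ell\|\varphi\|^2.
\end{equation}
By the explicit free evolution of Gaussians, for $\tau\geq0$ we have $\Pi(\tau)P(E)=O(T^{-\infty})$ if $E$ is disjoint from
\begin{equation}\label{micro}
\{|y-\tau p_Y|\leq\ell+h^{-3}+h\tau,\ |p_Y-q|\leq2u+h\}.
\end{equation}
An \emph{emitted wave} is a solution of one of the forms
\[
\phi(t)=U_a(t,s)\Pi(0)^*g,\qquad\phi(t)=\int_\Delta U_a(t,s)\Pi(0)^*g(s)\,ds,
\]
where $|p_{Y^\perp}|$ is bounded on the source $g$ by a moderate constant. In the second case, $\|g\|$ denotes the norm in $L^2(\Delta;\calH)$.

Fix $\delta\in(0,1]$, let $\ep=T^{-\delta(\mu-1)/100}$, and cut off the collisions between different blocks by
\[
J_L=\prod_{b\not\leq a}\Big(1-\theta\big(|\xi_{\ep^4L}^b|/\ep L\big)\Big).
\]
The next proposition says that emitted waves miss the other particles. It is the only place where $d\geq2$ is used.

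\begin{proposition}\label{miss}
There is $\beta=\beta(\delta)>0$ with the following property. Let $\ell\leq T^\beta$, let $T^\delta\leq L\leq T^{O(1)}$, and let $\Psi$ be a tame solution. Let $[t_n,t_n']$ be intervals with lengths in $[L,2L]$ and bounded overlap. Let $\phi_n$ be emitted by $g_n$ at times $s$ such that $L\leq t-s\leq4L$ for $t\in[t_n,t_n']$. Then for large $T$,
\begin{equation}\label{miss1}
\sum_n\big|\langle\phi_n(t_n'),J_{2L}\Psi(t_n')\rangle-\langle\phi_n(t_n),J_L\Psi(t_n)\rangle\big|\leq T^{-\beta}\Big(\sum_n\|g_n\|^2\Big)^{1/2},
\end{equation}
and for $t\in[t_n,t_n']$ and $L'\in\{L,2L\}$,
\begin{equation}\label{miss2}
\|(1-J_{L'})\phi_n(t)\|\leq T^{-\beta}\|g_n\|.
\end{equation}
\end{proposition}

\begin{proof}
Take $h=\ep^{20}$ and $r=\ep^4L$, and put
\[
w=|\dot J_L|+|\dot J_{2L}|+L^{-1}|J_{2L}-J_L|.
\]
This function vanishes on $A_{5\ep L}(a)$ and obeys the derivative bound of Proposition \ref{transfer}.

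\emph{Step 1: $\int w\,dt\la1$ along $r$-paths of duration $L$.} By Lemma \ref{convex}(i), each $f_{r,l}$ is convex along such a path. Hence the derivative of $\xi(t)=\xi_r(x(t))$ has total variation $O(K)$. Lemma \ref{polygon} gives $\la1$ pieces. On each of them $\xi=\tilde x+e$, with $\tilde x$ affine and $|e|\leq Cr$. We may take the speed of $\tilde x$ to be $O(K)$, by interpolating $\xi$ at the endpoints. Integration by parts gives $\int|\dot e|^2\la r$, so $\int|\dot e|\la\ep^2L$.

Let $F=\theta(|\cdot^b|/\ep L)$. The total variation of $F(\tilde x(t))$ is at most $2$, and
\[
\int\Big|\frac d{dt}\big(F(\xi)-F(\tilde x)\big)\Big|\,dt\la\int\Big(\frac{|\dot e|}{\ep L}+\frac r{(\ep L)^2}\Big)dt\la\ep.
\]
This bounds $\int|\dot J_L|$, and $J_{2L}$ is treated in the same way.

\emph{Step 2: averaging over rotations.} Let $\bar w$ be the average of $w$ over $Q\in SO(Y)$, acting on $y$ and $p_Y$. Let $\vartheta(y,p_Y)$ be a smooth cutoff which equals $1$ on
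\[
\{|y\wedge p_Y|\leq\ep^2L,\ |p_Y|\geq u,\ uL\leq|y|\leq10KL\}
\]
and vanishes unless these inequalities hold up to a factor of $2$. We claim that
\begin{equation}\label{averaged}
\int\vartheta\bar w\,dt\la\ep^{1/2}
\end{equation}
along every $r$-path of duration $L$ for $H_a$.

On such a path $y(t)$ is affine. If $\vartheta\neq0$ at some time, then $y(t)=\eta(t)\omega+O(\ep L)$ with $|\omega|=1$ and $\eta$ affine, and $L\la|\eta(t)|$ whenever $\vartheta\neq0$. On each piece from Lemma \ref{polygon}, let $\tilde z(t)$ be the affine approximation of $z(t)$.

The rotated curve $Qy(t)+z(t)$ is again an $r$-path. It meets $\supp w$ at a time when $\vartheta\neq0$ only if, for some $b\not\leq a$,
\[
|(Q\omega)^b+\tilde z^b(t)/\eta(t)|\la\ep.
\]
On one piece, the points $\tilde z^b(t)/\eta(t)$ lie on a line in $X^b$. Since $\dim X^b=d\geq2$, this line has a unit normal $e\in X^b$. Thus $e\cdot Q\omega$ is confined to an interval of length $\la\ep$. The projection of $e$ onto $Y$ has length bounded below, so the set of such $Q$ has Haar measure $\la\ep^{1/2}$. Summing over the pieces and applying Step 1 to the rotated paths proves \eqref{averaged}.

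Let $\mathbf L^\alpha$ run over the products of at most $k$ generators of $SO(Y)$, with $k>\frac12\dim SO(Y)$. Each $\mathbf L^\alpha\phi_n$ is a sum of waves of the same form as $\phi_n$, with other smooth momentum cutoffs and with sources of norm $\la\ell^k\|g_n\|$. By \eqref{smoothing} and Lemma \ref{momentum}, it is $\ell^{k+1}\|g_n\|$ times a tame solution for $H_a$. If $\beta$ is small, \eqref{micro} shows that its phase space measure is carried by $\{\vartheta=1\}$.

The transform $\calW$ is covariant under rotations. Sobolev's inequality on $SO(Y)$, applied to $Q\mapsto(\calW Q\phi_n)(x,p)$, therefore gives
\[
\int w\,d\mm_{\phi_n}\leq C\sum_\alpha\int\vartheta\bar w\,d\mm_{\mathbf L^\alpha\phi_n}.
\]
Proposition \ref{transfer} for $H_a$, with $\gamma=1$, now yields
\begin{equation}\label{phiside}
\int_{t_n}^{t_n'}\!\!\int w\,d\mm_{\phi_n(t)}\,dt\la\ell^{2k+2}\ep^{1/2}\|g_n\|^2.
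\end{equation}
The same Sobolev inequality in position space gives $\|(1-J_{L'})\phi_n\|^2\la\ell^{2k+2}\ep^{1/2}\|g_n\|^2$. Indeed, for fixed $z$ and $|y|\geq uL$, only a fraction $\la\ep^{1/2}$ of the rotations moves $x$ out of $A_{5\ep L}(a)$. This proves \eqref{miss2} for small $\beta$.

\emph{Step 3: pairing.} On $[t_n,t_n']$, let $J(t)$ interpolate linearly between $J_L$ and $J_{2L}$. Then
\[
\frac d{dt}\langle\phi_n,J\Psi\rangle=\langle\phi_n,\Op(\dot J-iI_aJ)\Psi\rangle.
\]
Here $|\dot J|\leq w$ and $\dot J\in(\ep L)^{-1}S$. Also $I_aJ\in(\ep L)^{-\mu}S\subset\ep L^{-1}S$, by the choice of $\ep$. Lemma \ref{calculus}(i) bounds the derivative by
\[
T^{o(1)}\int_Z(w+\ep/L)\,|\calW\phi_n|\,|\calW\Psi|,\qquad Z=\{x\in A_{\ep L/2}(a),\ \vartheta=1\}.
\]
The set $Z$ is a passage of size $10KL$. By Step 1 and Propositions \ref{passage} and \ref{transfer},
\[
\int\!\!\int_Z(w+\ep/L)\,d\mm_t\,dt\la1.
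\]
Together with \eqref{phiside} and the Cauchy--Schwarz inequality, this bounds the left side of \eqref{miss1} by $T^{o(1)}\ell^{k+1}\ep^{1/4}(\sum\|g_n\|^2)^{1/2}$. It remains to take $\beta$ small.
\end{proof}

\begin{corollary}\label{final}
There is $\beta_0>0$ such that the following holds for large $\tau$ and all $s$. Let $\phi(t)=U_a(t,s)\Pi(0)^*g$, where $\ell$, $|q|$, $u^{-1}$ and the momenta $|p_{Y^\perp}|$ of $g$ are at most $\tau^{\beta_0}$. Then
\[
\|U(t,s+\tau)\phi(s+\tau)-\phi(t)\|\leq\tau^{-\beta_0}\|g\|\qquad\text{for all }t\geq s+\tau.
\]
\end{corollary}

\begin{proof}
Let $\|g\|=1$, $L=T$, $t_1=s+L$ and $t_2\in[s+2L,s+3L]$, and suppose first that the parameters are moderate. The vector $e=\phi(t_2)-U(t_2,t_1)\phi(t_1)$ is tame. Proposition \ref{miss} with $\Psi(t)=U(t,t_2)e$ gives $\|e\|^2\leq CT^{-\beta}$. If instead $t_2\in[s+L,s+2L]$, we compare both times with $s+3L$. The diagonal principle extends the bound to parameters of size $L^{\beta_0}$. We then sum over $L=2^j\tau$ and decrease $\beta_0$.
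\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $G$ be the set of all particles and let $c=a$ have at least two blocks. As the parameters vary, the vectors $\Pi(0)^*g$ span a dense subspace. On each of them $U(0,t)U_a(t,0)$ is Cauchy by Corollary \ref{final}.
\end{proof}

\section{Description of $\Hint$}
Let $\calN$ be the orthogonal complement of the ranges of all $\Omega_a$ for which $a$ has at least two blocks. Our aim is to prove that $\calN\subset\Hint$. Throughout this section, $\psi\in\calN$ is a unit vector.

\subsection{Two properties of non-scattering states}
\begin{lemma}\label{regular}
For all $k$ and $\kappa>0$, $\sup_t\|\langle p\rangle^k\theta(|x|/R)\psi_t\|\leq C_{k,\kappa}R^\kappa$ for $R\geq1$.
\end{lemma}

\begin{proof}
It suffices to show, for all $A$ and $m$, that $\|\pi_{q}\theta(|x|/R)\psi_s\|\leq C\lambda^{-m}$ when $\lambda=|q|$ is large and $R\leq\lambda^A$. Let $\|\varphi\|=1$ and $\varphi(t)=U(t,s)\theta(|x|/R)\pi_q\varphi$. Choose $a$ for $q$ by \eqref{cut}, and let $Y=X_a$.

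Fix $A_2\gg A_1\gg A+m$ and put $t_j=s+\lambda^{A_j}$. By Lemma \ref{momentum}, on $[t_1,t_2]$ the vector $\varphi(t)$ is located in $A_{t-s}(a)$. So by \eqref{decay},
\[
\varphi(t_2)=U_a(t_2,t_1)\varphi(t_1)+O(\lambda^{-m}).
\]
The same lemma shows that $\varphi(t_1)=\Pi(0)^*g+O(\lambda^{-\infty})$, where $\Pi$ is centered at $q_Y$ with $u=|q_Y|/4$ and $\ell=\lambda^{A_1+2}$, and $g$ has momenta at most $2\lambda$. By Corollary \ref{final}, $U(0,t_2)\varphi(t_2)$ is within $C\lambda^{-m}$ of $\Ran(\Omega_a)$. Hence $|\langle\psi_s,\varphi(s)\rangle|\leq C\lambda^{-m}$.
\end{proof}

Let $R=T^{n(T)}$, where $n(T)\to\infty$ sufficiently slowly. By Lemma \ref{regular},
\[
\Psi(t)=\theta(|x|/R)\psi_t
\]
is a tame solution. From now on, $\mm_t$ and $\calT$ refer to it.

\begin{lemma}\label{noout}
Fix a splitting and $\delta\in(0,1]$. Let $L=T^\delta$, $\ell\leq T^{\beta(\delta)}$ and $t(s)=L\lfloor s/L\rfloor+2L$. Then for large $T$,
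\[
\int_{-L}^{T^2}\|\Pi(t(s)-s)J_L\Psi(t(s))\|^2\,ds\leq1.
\]
\end{lemma}

\begin{proof}
Let $g(s)=U'(s,t(s))\Pi(t(s)-s)J_L\Psi(t(s))$ on $[-L,T^2]$, and let $g=0$ elsewhere. We may truncate its momenta at a moderate level. For an interval $\Delta$ of the dyadic grid of mesh $L'=2^jL$, let $\phi_\Delta$ be the wave emitted by $g$ during $\Delta$, and let $t_\Delta=\sup\Delta+L'$. Put
\[
F_{L'}=\sum_{|\Delta|=L'}\langle\phi_\Delta(t_\Delta),J_{L'}\Psi(t_\Delta)\rangle.
\]
Then $F_L=\|g\|^2$. If $\hat\Delta$ is the parent of $\Delta$, then $t_{\hat\Delta}-t_\Delta\in\{L',2L'\}$, and $\phi_{\hat\Delta}$ is the sum of the waves of its two children. So \eqref{miss1} gives $|F_{2L'}-F_{L'}|\leq T^{-\beta}\|g\|$.

Stop when $L'$ is comparable to $T^A$, with $A$ large. Only two intervals then remain, and \eqref{miss2} removes $J_{L'}$. The factor $\theta(|x|/R)$ in $\Psi$ can be moved onto the sources, since its commutator with the dynamics is $O(T^{-\infty})$ on tame vectors. We apply Corollary \ref{final} for each emission time $s$ and use $\psi\perp\Ran(\Omega_a)$. This gives
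\[
|F_{L'}|\leq C\big(T^{-\beta}+T^{1-A\beta_0}\big)\|g\|.
\]
Altogether, $\|g\|^2\leq CT^{-\beta}\log T\,\|g\|$.
\end{proof}

\subsection{Non-scattering states do not break up}
We choose a hierarchy of scales, all powers of $T$, starting from $\rho_{N+1}=T^{1/2}$. Given $\rho_{n+1}$ with $n\geq2$, let $L_n=\rho_{n+1}^{1/4}$, and choose $\rho_n$ with $\rho_n^2\leq\min(L_n,T^\beta)$. Here $\beta$ is the exponent of Lemma \ref{noout} for $L=L_n$. Finally, put $\rho_1=\rho_2^{1/2}$, and fix $h$ by $r_0=\rho_2^{1/4}$.

A set $B$ of $n$ particles is \emph{isolated} if $|x_j-\bar x_B|\geq\rho_{n+1}^{1/2}$ for all $j\notin B$. Its \emph{breakup set} is
\[
\calO_B(v)=\{(x,p)\mid\rho_n\leq|x^B|\leq2\rho_n,\ x^B\cdot p\geq v|x^B|,\ B\text{ is isolated}\}.
\]

We first construct an observable which expresses that the blocks of a partition $c$ stay slow and small, and which can decrease only through breakups. Given $x$, select each subset $B$ of a block of $c$, with $|B|\geq2$, independently with probability
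\[
\theta_B=\theta(|x^B|/\rho_{|B|}).
\]
Let $\mathbf a\leq c$ be the finest partition in which each selected set lies in a block. A partition is \emph{possible} at $x$ if $\mathbf a$ equals it with positive probability. With $C_1=C_0+1$ and $u$ moderate, define
\[
\sigma_c(\tau,x,p)=\theta\Big(\frac{|x^c|}{4C_1u\tau}\Big)\,\mathbb E\,F(p^c_{\mathbf a}),\qquad F(p)=\theta\Big(\frac{\langle p\rangle_u}{C_1u}\Big).
\]
The variable $\tau$ plays the role of time.

\begin{lemma}\label{slow}
Let the blocks of $c$ have at most $n$ elements, and let $\rho_{n+1}\la\tau$. Then $\sigma_c$ is admissible and is supported in $\{|x^c|\leq8C_1u\tau\}$. It equals $1$ if $|x^c|\leq u\tau$ and $|p^c_{a'}|\leq u$ for all possible $a'$. Moreover,
\[
\dot\sigma_c=d_0-\sum_B\frac{x^B\cdot p}{|x^B|}\,d_B,\qquad0\leq d_0\in\tau^{-1}S,\quad0\leq d_B\in\rho_{|B|}^{-1}S.
\]
In the region where each block of $c$ is at distance at least $2\rho_{n+1}^{1/2}$ from all other particles, the following hold.
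\begin{enumerate}
\item[(i)] The support of $d_B$ is a passage of size $2\rho_{|B|}$, on which $B$ is isolated and $\rho_{|B|}\leq|x^B|\leq2\rho_{|B|}$.
\item[(ii)] $\supp\nabla_{p^b}\sigma_c\cap\{|x^b|\leq r\}$ is a passage of size $Cr$.
\end{enumerate}
\end{lemma}

\begin{proof}
If two selected sets overlap and are not nested, their union is selected with probability one. So the nontrivial blocks of $\mathbf a$ are selected sets. Such a block $B$ has $|x^B|\leq2\rho_{|B|}$. It is at distance at least $c_1\rho_{|B|+1}$, for a constant $c_1>0$, from any other particle $j$ of the same block of $c$; otherwise $B\cup\{j\}$ would be selected. Pairs $b\leq c$ with $|x^b|\leq\rho_2$ are always selected, which gives admissibility.

Let $d_0$ be the term in which the derivative falls on the first factor. On its support, $|x^c|\geq4C_1u\tau$ and some possible $a'$ has $|p^c_{a'}|\leq2C_1u$. Since $|x^{a'}|\leq C\rho_n$, the derivative of $|x^c|$ is at most $2C_1u+CK\rho_n/(u\tau)\leq4C_1u$. Thus $|x^c|/\tau$ does not increase, and $d_0\geq0$.

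The derivative of the second factor is
\[
\sum_B\dot\theta_B\,\mathbb E\big[F(p^c_{a^+})-F(p^c_{a^-})\big],
\]
where $a^+$ and $a^-$ are the partitions obtained with $B$ selected and not selected. If $\dot\theta_B\neq0$ and $a^+\neq a^-$, then by the first paragraph $B$ is a block of $a^+$, and $a^-$ is obtained by subdividing it. So $p^c_{a^-}=p^c_{a^+}+p^B_{a^-}$.

By Lemma \ref{convex}(i), the gradient of $\langle\cdot\rangle_u$ is orthogonal to $X^B$ at $p^c_{a^+}$. By convexity, the bracket above is nonnegative. If $|p^B_{a^-}|\leq u$, the gradient is orthogonal to $X^B$ along the whole segment, and the bracket vanishes. This gives the formula for $\dot\sigma_c$, and it gives (i) with the subspace $X^B\cap X_{a^-}$.

Similarly, $\nabla_{p^b}F(p^c_{a'})$ vanishes unless $b\not\leq a'$ and the two blocks of $a'$ that meet $b$ have relative speed at least $c_1u$. Their centers are within $C|x^b|$ of each other, which gives (ii).
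\end{proof}

The following is the main estimate. Let $T_n=(2(N-n)+1)T$.

\begin{proposition}\label{nobreak}
For $2\leq n\leq N$ there is $\kappa>0$ such that, for $|G|=n$ and large $T$,
\[
\int_0^{T_n}\mm_t\big(\calO_G(T^{-\kappa})\big)\,dt\leq\rho_nT^{-\kappa}.
\]
\end{proposition}

\begin{proof}
We use induction on $n$. Let $\kappa$ work for all smaller sets; if $n=2$, any $\kappa>0$ will do. Write $\rho=\rho_n$. By the diagonal principle, it suffices to bound the time spent in $\calO_G(v)$ by $T^{o(1)-\kappa'}\rho$ for all moderate $v$, with some $\kappa'>0$ independent of $v$. We use the isolation cutoffs
\[
\iota_k=\prod_{j\notin G}\Big(1-\theta\big(k|x_j-\bar x_G|\,\rho_{n+1}^{-1/2}\big)\Big).
\]

\emph{Step 1: the motion becomes radial.} Let $r=\langle x^G\rangle_{\rho_1}$, formed in $X^G$, so that $\dot r=x^G\cdot p/r+O(K\rho_1/r)$. Let $\omega$ be smooth, bounded and nondecreasing, with $\omega=0$ below $\frac14$ and $\omega'=1$ on $[\frac12,3]$. For a small constant $\eta>0$, put
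\[
\sigma=\iota_2\,\omega(r/\rho)\Big(1-\theta\big(12v^{-1}\dot r\,(\rho/r)^{\eta^2}\big)\Big).
\]
On its support we have $\dot r\geq v/48$ and $\rho/4\leq r\la\rho$, the last because $\dot r\leq2K$. Group the particles of $G$ into the connected components of the pairs with $|x^b|\leq C_0\rho_1$. For the resulting partition $a'$ we have $|p^G_{a'}|\geq v/50$. So $\supp\sigma$ is a passage of size $\la\rho$. By Lemma \ref{convex}, $\sigma$ is admissible and $\DD\sigma\in\rho^{-1}S$. Hence $\var\sigma\la1$.

The derivative of $\dot r\,r^{-\eta^2}$ has the sign of $r\ddot r-\eta^2\dot r^2$. With $\mathcal R=\supp\sigma\cap\{r\ddot r\leq\eta^2\dot r^2\}$, we therefore have
\[
\rho\dot\sigma\geq\tfrac v2\chi_{\calO_G(v)}-T^{o(1)}\big(\chi_{\mathcal R}+h\chi_{\supp\sigma}\big).
\]
We apply \eqref{transport} and average over the final time $t_1\in[T_n,T_n+T]$. This gives
\begin{equation}\label{step1}
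\int_0^{T_n}\mm_t(\calO_G(v))\,dt\la\int_0^{T_n+T}\mm_t(\mathcal R)\,dt+h\rho.
\end{equation}

Fix a large constant $A_0$. By the pigeonhole principle applied to the pair distances, we may choose $\eta$ so that each $x^G$ admits a number $\lambda\in[\eta,1]$ and a splitting $(G,c)$ with
\[
|x^c|\leq\lambda|x^G|,\qquad|x^b|\geq40A_0\lambda|x^G|\quad\text{for }b\subset G,\ b\not\leq c.
\]
On $\mathcal R$, inequality \eqref{radial} says that $p^G_{a'}$ is within $\eta\dot r$ of $\dot r\,x^G_{a'}/r$ whenever $x^G\in A_{\rho_2}(a')$. Round $4\lambda\dot r$ up to a power of two $u$, and round $r/\dot r$ and $\dot r\,y/r$ to points $\tau_0$ and $q$ of sufficiently fine grids. This covers $\mathcal R$ by $\la1$ sets of the form
\begin{align*}
\mathcal Z=\{&|y-\tau_0q|\leq u\tau_0,\ |p_Y-q|\leq u,\ |x^c|\leq u\tau_0,\ \iota_4=1,\\
&|p^c_{a'}|\leq u\text{ for all possible }a'\}.
\end{align*}
Here $u$, $|q|$ and $\tau_0/\rho$ are moderate, and $|q^b|\geq A_0u$ for $b\subset G$ with $b\not\leq c$. It remains to bound the time spent in one such set.

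\emph{Step 2: the fragments separate.} Define $\Pi$ with center $q$, width $2u$ and $\ell=3u\tau_0$. By \eqref{micro}, for $\tau\geq\tau_0$ the operator $\Pi(\tau)$ is microlocalized in
\[
O_\tau=\{|y-\tau q|\leq9u\tau,\ |p_Y-q|\leq5u\}.
\]
Let $\sigma=\iota_4\sigma_c$, which is a symbol in the variables of $Y^\perp$, and let $\Sigma_\tau$ be its support at time $\tau$. We consider $\tau_0\leq\tau\leq2L_n$. If $A_0$ is large, then
\begin{equation}\label{separated}
x\in A_{u\tau}(a)\qquad\text{on }O_\tau\times\Sigma_\tau.
\end{equation}
So Lemma \ref{slow} applies there, and the union of these sets over $\tau\in[L,2L]$ is a passage of size $\la L$.

Let $\varphi_s(\tau)=\Pi(\tau)\Psi(s+\tau)$. It satisfies
\[
i\partial_\tau\varphi_s=H'(s+\tau)\varphi_s+\Pi(\tau)I_a\Psi.
\]
Let $\nn_{s,\tau}$ be its phase space measure in the variables of $Y^\perp$. For any sets $E_\tau$ in those variables,
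\begin{equation}\label{compare}
\iint\nn_{s,\tau}(E_\tau)\,ds\,d\tau\la\rho\,\calT\Big(\bigcup_\tau O_\tau\times E_\tau\Big).
\end{equation}
To see this, fix $t=s+\tau$ and a point of the phase space of $Y^\perp$. Insert, to the right of $\Pi(\tau)$, the observable $P$ of the union of those $O_\tau$ for which the point lies in $E_\tau$. Then apply \eqref{smoothing} and $P^2\leq P$.

Let $t(s)$ be as in Lemma \ref{noout}, with $L=L_n$. We integrate the derivative of $\langle\varphi_s,\Op(\sigma)\varphi_s\rangle$ from $\tau_0$ to $t(s)-s$, and then integrate over those $s$ with $s+\tau_0\in[0,T_n+T]$. All times involved lie in $[0,T_n+2T]$, where the induction hypothesis holds. Using Lemma \ref{calculus}, we estimate the resulting terms as follows.

\begin{itemize}
\item \emph{The initial term.} On $\mathcal Z$ we have $\sigma=1$, $|y-\tau_0p_Y|\leq2u\tau_0$ and $|p_Y-q|\leq u$. So the cutoffs in $\Pi(\tau_0)$ equal $1$ microlocally there. The initial term is therefore at least $\frac12\int_0^{T_n+T}\mm_t(\mathcal Z)\,dt-T^{o(1)}h\rho$.

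\item \emph{The final term.} By \eqref{separated}, we may replace $\Psi$ by $J_{L_n}\Psi$. Lemma \ref{noout} then shows that this term is $\la1$.

\item \emph{The terms $d_0$ and $\dot\iota_4$.} We have $d_0\geq0$ and $\dot\iota_4\in h\tau^{-1}S$. So these terms are bounded below by $-T^{o(1)}h\iint\tau^{-1}\nn_{s,\tau}(\Sigma_\tau)$. By \eqref{compare} and Proposition \ref{passage}, applied on dyadic intervals of $\tau$, the loss is $\la h\rho$.

\item \emph{The terms $d_B$.} Outside $\calO_B(T^{-\kappa})$, their symbols are at least $-T^{o(1)-\kappa}\rho_{|B|}^{-1}$. By \eqref{compare}, Lemma \ref{slow}(i), Proposition \ref{passage} and the induction hypothesis, the loss is $\la(T^{-\kappa}+h)\rho$.

\item \emph{The terms $he_b$ of Lemma \ref{calculus}(ii).} Decompose them dyadically in $|x^b|$. By \eqref{compare}, Lemma \ref{slow}(ii) and Proposition \ref{passage}, they contribute $\la h\rho$.

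\item \emph{The source $\Pi(\tau)I_a\Psi$.} For $\tau\in[L,2L]$, \eqref{separated} shows that $I_a$ agrees with an element of $L^{-\mu}S$ near $O_\tau\times\Sigma_\tau$. We use Cauchy--Schwarz, then \eqref{compare} for both $\Psi$ and $I_a\Psi$, and then Proposition \ref{passage}. The contribution is $\la\rho L^{1-\mu}$, and its sum over dyadic $L\geq\tau_0$ is $\la\rho^{2-\mu}$.
\end{itemize}
It follows that
\[
\int_0^{T_n+T}\mm_t(\mathcal Z)\,dt\la\rho\,\big(h+T^{-\kappa}+\rho^{1-\mu}\big).
\]
Together with \eqref{step1}, this completes the induction.
\end{proof}

\begin{corollary}\label{confined}
For every $\psi\in\calN$,
\[
\lim_{\beta\to0^+}\limsup_{t\to\infty}\|\chi_{|x|>t^{1-\beta}}\psi_t\|=0.
\]
In particular, $\calN\subset\Hint$.
\end{corollary}

\begin{proof}
Let $c$ have a single block containing all the particles, and let $u$ be moderate. Apply \eqref{transport} on $[0,T]$ to $\sigma_c$, with $\tau=T+t$. By Lemma \ref{slow} and Proposition \ref{passage}, $\var\sigma_c\la1$. By Proposition \ref{nobreak}, the negative part of $\dot\sigma_c$ contributes $o(1)$.

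At $t=0$ we have $\sigma_c=1$ on $\{|x|\leq\rho_N\}$, because the set of all particles is selected there. Hence $\int\sigma_c\,d\mm_0\to1$, and so $\int\sigma_c\,d\mm_T\to1$. This implies $\|\chi_{|x|>17C_1uT}\psi_T\|\to0$ for every moderate $u$. The diagonal principle finishes the proof.
\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem \ref{main}(ii) and Theorem \ref{spatial}]
Let $\calH_a=\Omega_a(\Hint^a\otimes L^2(X_a))$. If $\psi=\Omega_a\varphi\in\calH_a$, then for every continuous $F$ vanishing at infinity,
\begin{equation}\label{velocity}
U(0,t)F(x/t)\psi_t\longrightarrow\Omega_aF(p_a)\varphi.
\end{equation}
The distribution of $p_a$ is absolutely continuous on $X_a$, so it gives no mass to smaller collision planes. Hence the spaces $\calH_a$ are mutually orthogonal.

We now argue by induction on $N$. If $a$ has at least two blocks, the result for its blocks and the chain rule for wave operators give $\Ran(\Omega_a)=\bigoplus_{a'\leq a}\calH_{a'}$. So $\calN^\perp$ is the sum of these $\calH_a$, and in particular $\Hint\subset\calN$. Corollary \ref{confined} gives $\calN=\Hint$, which proves (ii).

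For all channels except the free one, the asymptotic velocity in \eqref{velocity} lies in a collision plane. Therefore
\[
\lim_{t\to\infty}\|\chi_{A_{vt}}\psi_t\|=\|\chi_{A_v}(p)\,\Omega^*\psi\|\qquad\text{for all }\psi\in\calH,\ v>0.
\]
Both statements of Theorem \ref{spatial} follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{periodic}]
We use the following theorem of M\o ller and Skibsted \cite{MS}, as restated in \cite[Section 2.1]{Sk}. Under our hypotheses, the eigenvalues of $U(1,0)$ and of the monodromy operators of the subsystems form a closed countable set. If $g$ is a bounded Borel function supported away from this set and $s>\frac12$, then every $\varphi\in\Ran g(U(1,0))$ satisfies
\[
\int_0^\infty\|\langle x\rangle^{-s}\varphi_t\|^2\,dt<\infty.
\]
Such $\varphi$ are dense in $\calH_{\mathrm{pp}}^\perp$. For $0<\beta<1$, the choice $2s(1-\beta)=1$ gives $\liminf_t\|\chi_{|x|\leq t^{1-\beta}}\varphi_t\|=0$. By Corollary \ref{confined}, $\varphi$ is orthogonal to $\calN=\Hint$. Conversely, the orbit of a state in $\calH_{\mathrm{pp}}$ is precompact, so such a state lies in $\Hint$.
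\end{proof}

\section{Examples}\label{Examples}
\begin{example}[Conical decay]
In Example \ref{ex1}, Theorem \ref{spatial} gives the spatial description that \cite{BM2} obtains for wide cones, although the cones are now narrow. No state can keep crossing them at linear distance from their walls. Theorem \ref{main} also resolves $\Ran(\Omega)^\perp$ into channels.
\end{example}

\begin{example}[Oscillating field]
Theorem \ref{periodic} applies to Example \ref{ex2} for all masses and charges and for every continuous field, whatever its strength and frequency. Since Floquet bound states have precompact orbits, every state satisfies
\[
\lim_{E\to\infty}\limsup_{t\to\infty}\|\chi_{p^2>E}\psi_t\|=0.
\]
This is the finite energy property asked for in \cite{Sk}. Theorem \ref{main} continues to apply when the field is a sum of finitely many incommensurate oscillations.
\end{example}

\appendix
\section{Convex Functions and Classical Paths}
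\begin{proof}[Proof of Lemma \ref{convex}]
We follow the constructions of \cite{Gr,Yf}. Consider the two cases
\[
k=2,\quad f=|x|^2,\qquad\text{and}\qquad k=1,\quad f=C_*\sum_{i<j}m_im_j|x_i-x_j|+l\cdot x.
\]
For large $C_*$, Jensen's inequality gives $|x^a|^k\leq f(x)-f(x_a)\leq C|x^a|^k$ in both cases. Let $\nu_a=\Lambda^{N-\#a}$ with $\Lambda$ large, and put
\[
g(x)=\max_a\big(f(x_a)+\nu_a\rho^k\big).
\]
Suppose that $a$ attains the maximum. Comparison with the finest partition gives $|x^a|^k\leq\nu_a\rho^k$. Also $|x^b|>3\rho$ for all $b\not\leq a$. Otherwise, merging the two blocks that meet $b$ would lower $f(x_a)$ by at most $C'\nu_a\rho^k$ and raise $\nu_a\rho^k$ by more.

It follows that $g$ is independent of $x^b$ where $|x^b|<3\rho$. Further, $g-f=O(\rho^k)$ and $\nabla(g-f)=O(\rho^{k-1})$. Within distance $\rho$ of $A_{C_0\rho}(a')$, only partitions $a\leq a'$ can attain the maximum. Convolve $g$ with an even mollifier of radius $\rho$. For $k=1$ call the result $f_{\rho,l}$, and for $k=2$ call it $r^2$. All claims except \eqref{radial} and the convexity of $r$ follow directly.

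For $k=2$, let $x'$ be distributed around $x$ according to the mollifier, and let $a'$ be the maximizing partition at $x'$. Since $g$ is convex and piecewise quadratic,
\[
r^2\geq\mathbb E|x'_{a'}|^2,\qquad r\dot r=\mathbb E\,x'_{a'}\cdot p,\qquad r\ddot r+\dot r^2\geq\mathbb E|p_{a'}|^2.
\]
Hence $\mathbb E|p_{a'}-\dot r\,x'_{a'}/r|^2\leq r\ddot r$, so $r$ is convex. If $x\in A_{C_0\rho}(a)$ then $a'\leq a$. Projecting onto $X_a$ and using $\mathbb Ex'=x$ gives \eqref{radial}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{polygon}]
We use induction on $N$, the case $N=1$ being trivial. Let $\Lambda=\log(2+KL/r)$. Along the path, the functions $f_{r,l}$ are convex and comparable to $|x|+r$. So we can cut the time interval into $O(\Lambda)$ intervals $\Delta$, on each of which $R\leq f_{r,0}\leq2R$ for some $R\geq r$.

If $R\leq Cr$, the path is within $O(r)$ of $0$ on $\Delta$. Otherwise, convexity gives
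\[
|\dot\xi_r|\leq C\min\big(K,R/\dist(t,\partial\Delta)\big),
\]
so $\xi_r$ has length $O(R\Lambda)$ on $\Delta$. Cut $\Delta$ into $O(\Lambda)$ intervals on which $\xi_r$ moves by a small multiple of $R$. By \eqref{cut}, on each of them there is a partition $a$ into two blocks such that the path stays in $A_r(a)$. There $x_a$ is affine, and the internal coordinates of the two blocks are $r$-paths of smaller systems. The induction hypothesis applies to these.
\end{proof}

\section{Proofs of the Phase Space Estimates}
\begin{proof}[Proof of Lemma \ref{momentum}]
We first show that (i) implies (ii) for the same Hamiltonian. By (i), $\varphi(t)$ keeps its momenta within $C'\lambda^{1/2}$ of $q$. Let $F$ equal $1$ below $-1$ and $0$ above $0$, with $-F'=g^2$ and $g$ smooth. For $t\geq s$ put $v=l\cdot q-\lambda^{2/3}$, and evaluate $F$ and $g$ at $l\cdot x-r-(t-s)v$. Then
\[
\frac d{dt}\langle\varphi,F\varphi\rangle=-\langle g\varphi,(l\cdot p-v)g\varphi\rangle\leq O(\lambda^{-\infty}).
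\]
The case $t\leq s$ is symmetric.

We prove (i) by induction on $N$. It then holds for every $U_a$ with at least two blocks. Let $\lambda=|q-q'|$. We may assume that $|t-s|\leq\lambda^m$ and, after taking adjoints, that $|q|\geq\lambda/2$. Choose $a$ for $q$ by \eqref{cut}, and iterate Duhamel's formula $n$ times in $I_a$. Each factor $U_a$ or $V_b$ moves the momentum by at most $\lambda^{1/2}$, up to $O(\lambda^{-\infty})$. So only the remainder
\[
\int U(t,t_n)I_a(t_n)U_a(t_n,t_{n-1})\cdots I_a(t_1)U_a(t_1,s)\pi_q\,dt_1\cdots dt_n
\]
can contribute. Write $V_b=\sum_rV_{b,r}$ over dyadic $r\geq1$, where $V_{b,r}$ is supported in $|x^b|\leq2r$ and all its derivatives are $O(r^{-\mu})$.

Consider the term with labels $(b_j,r_j)$. Suppose $b_j=b_k$. By (ii), applied in the directions $\pm q^{b_j}$, the integrand is $O(\lambda^{-\infty})\prod r_i^{-\mu}$ unless $|t_j-t_k|\leq C(r_j+r_k)/\lambda$. For each pair $b$, integrate freely over the time of one occurrence with the least $r_j$. Every other $t_k$ is then confined to an interval of length $Cr_k/\lambda$. Since $\sum_rr^{1-\mu}<\infty$, the remainder is $O(\lambda^{(m+1)N^2-n})$. We take $n$ large.
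\end{proof}

\begin{proof}[Proof of Lemma \ref{calculus}]
We use the standard Weyl calculus \cite{Zw}. The operator $\calW^*\sigma\calW$ has Weyl symbol $e^{\mathcal L}\sigma$, where $\mathcal L=\frac14(h^{-4}\Delta_x+h^4\Delta_p)$ maps $S$ into $h^2S$. Truncating the series for $e^{-\mathcal L}$ gives (i).

In (ii), the kinetic energy contributes exactly $p\cdot\nabla_x\sigma$. Split $V_b$ into $V_b^{\rm in}=V_b\,\theta(8|x^b|/r_0)$ and a remainder $V_b^{\rm out}\in S$. The commutator with $V_b^{\rm out}$ expands into terms $\partial^\alpha V_b^{\rm out}\,\partial^\alpha_{p^b}\sigma$ with $\alpha\neq0$. By \eqref{decay}, these have the stated form.

For $V_b^{\rm in}$, write $\sigma=\sigma_1+\sigma_2$ with $\sigma_1=\sigma\,\theta(2|x^b|/r_0)$. The products of $V_b^{\rm in}$ with $\Op(\sigma_2)$ are $O(T^{-\infty})$, because the supports are separated. The symbol $\sigma_1$ is independent of $p^b$. On tame vectors we may therefore quantize it with a cutoff in $p_b$ only, and the resulting operator commutes with $V_b^{\rm in}$.
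\end{proof}

\begin{proof}[Proof of Proposition \ref{passage}]
Let $F$ be smooth and odd, with $F=0$ on $[-1,1]$, $0\leq F'\leq1$ and $|F(s)-s|\leq2$. Fix $\kappa>0$ with $T^\kappa\leq h^{-1/2}$. Put $r_k=r_0T^{\kappa k}$ for $0\leq k\leq n$, where $r_n$ exceeds the length of the time interval.

\emph{Step 1: a velocity observable of bounded variation.} Fix $l$ and let $f_k=f_{r_k,l}$. Then $\dot f_k$ is admissible, $\ddot f_k\geq0$, and $\DD\dot f_k\in r_k^{-1}S$. For moderate $v$, let
\[
E_k(v)=\{|\dot f_k-\dot f_{k+1}|\geq v\},\qquad\mathcal Q(v)=\sum_{k<n}r_k^{-1}\calT(E_k(v)).
\]
With $v_k=8^{-k}v$, define
\[
\Phi_n=\dot f_n,\qquad\Phi_k=\Phi_{k+1}+v_kF\big((\dot f_k-\Phi_{k+1})/v_k\big).
\]
Then $|\Phi_k-\dot f_k|\leq2v_k$ and $\DD\Phi_k=(1-F')\DD\Phi_{k+1}+F'\DD\dot f_k$. The coefficient $F'$ is supported in $E_k(v_k/2)$. Hence
\[
\dot\Phi_k\geq0,\qquad\var\Phi_k\la1+\mathcal Q(v_n/2).
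\]

The function $g_k=(f_k-f_{k+1})/r_{k+1}$ is bounded. For a large constant $C$, put
\[
\sigma=g_k\,vF\big((\Phi_k-\Phi_{k+1})/8v\big)+C(\Phi_k+\Phi_{k+1}).
\]
In $\dot\sigma$, the coefficients of $\dot\Phi_k$ and $\dot\Phi_{k+1}$ are nonnegative. The remaining term is $r_{k+1}^{-1}(\dot f_k-\dot f_{k+1})\,vF$. It is nonnegative, it is supported in $E_k(4v)$, and it is at least $v^2/r_{k+1}$ on $E_k(28v)$. So \eqref{transport} gives
\[
\mathcal Q(28v)\la T^\kappa\big(1+h\,\mathcal Q(v_n/2)\big).
\]
Since $\mathcal Q$ is polynomially bounded, finitely many iterations give $\mathcal Q(v)\la T^\kappa$ for every moderate $v$.

Let $W$ be the difference of the symbols $\Phi_0$ built from $l$ and from $0$, and let $\xi=\xi_{r_0,l}$. Then $W$ is admissible, $|W-\dot\xi|\leq4v$, and $\var W\la T^\kappa$.

\emph{Step 2: the time of passage.} Let $\mathcal P(L,v)=L^{-1}\calT(\{|\xi|\leq L,\ |\dot\xi|\geq v\})$. Let $\omega$ be nondecreasing, with $\omega'=1$ on $[-1,1]$ and $\supp\omega'\subset[-2,2]$. Applying \eqref{transport} to $\omega(\xi/L)F(W/8v)$ gives, in the same way,
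\[
\mathcal P(L,28v)\la T^\kappa+h\,\mathcal P(2L,4v).
\]
By iteration, $\mathcal P(L,v)\la T^\kappa$. Therefore
\[
\gamma_l=\theta(|\xi|/L)\big(1-\theta(|W|/8v)\big)
\]
satisfies the required bounds, and it equals $1$ where $|\xi|\leq L$ and $|\dot\xi|\geq20v$.

On $A_{C_0r_0}(a)$ we have $\xi=l\cdot x$ and $\dot\xi=l\cdot p$ for $l\in X_a$. We decrease $v$ by a constant factor and sum $\gamma_l$ over an orthonormal basis of $Y$ to obtain $\gamma$. Since $\kappa$ is arbitrary, $\calT(Z)\la L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
We use dynamic programming. We may assume $M\geq\ep$. Let
\[
\sigma_0(x,p)=\sup\int_0^\infty e^{-t/L}w\,dt,
\]
where the supremum is over the $\ep^4L$-paths that arrive at $x$ with velocity $p$ at time $0$, a corner at time $0$ being allowed. Then $0\leq\sigma_0\leq2M$. The function $\sigma_0$ is lower semicontinuous, since a small Galilean transformation of a path is a path. It is independent of $p^b$ where $|x^b|<\ep^4L$. Starting with a segment of free motion shows that
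\[
p\cdot\nabla_x\sigma_0\leq\sigma_0/L-w
\]
in the sense of distributions.

Let $\omega\geq0$ be smooth and supported in $[-1,1]$, with $\sum_n\omega(\cdot-n)=1$. Let $(x',p')$ have a smooth density at the scales $|x'|\leq\ep^8L$ and $|p'|\leq\ep^8$. Put
\[
\sigma(t,x,p)=\sum_n\omega(t/L-n)\,\mathbb E\,\sigma_0\big(x+x'+(t-nL)p',\,p+p'\big).
\]
Then $\sigma/M$ is admissible, and $\DD\sigma\in M\ep^{-12}L^{-1}S$. By the derivative bound on $w$,
\[
\dot\sigma\leq-w+CM/L+T^{o(1)}\ep^3/L.
\]
Now apply \eqref{transport} to $\gamma\sigma/M$, and use $h\ep^{-12}\leq1$.
\end{proof}

\end{document}
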